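\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb}
\newcommand{\Cn}{\mathbf{C}^n}
\newcommand{\Rn}{\mathbf{R}^n}
\newcommand{\Rnp}{\mathbf{R}_+^n}
\newcommand{\Tn}{\mathbf{T}^n}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\MA}{\mathrm{MA}}
\newcommand{\Log}{\mathrm{Log}\,}
\newcommand{\Vol}{\mathrm{Vol}}
\newcommand{\conv}{\mathrm{conv}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\htau}{\widehat\tau}
\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}

\begin{document}

\title{Leading exponents and an exact formula for residual measures of plurisubharmonic functions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\small {\bf Abstract.}
The residual Monge--Amp\`ere mass of a plurisubharmonic function $u$ is known to be at least $n!$ times the covolume of its Newton polyhedron. We turn this bound into an identity. The mass equals $n!$ times the covolume of a convex subset of the polyhedron, formed by the leading exponents of the entire plurisubharmonic functions of logarithmic growth that are at least as singular as $u$. This holds whenever the Monge--Amp\`ere operator is defined on $u$, including the cases where multiplier ideals fail to determine the mass. We also compute the covolume of the corresponding set of initial exponents of germs.
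}

\section{Introduction}

For a subharmonic function of one variable, a point mass of the Riesz measure is just the coefficient of the logarithm in the asymptotics of the function. Point masses of the Monge--Amp\`ere measure in $\Cn$ are much harder to find. We normalize $d^c$ by $(dd^c\log|z|)^n=\delta_0$, and denote by $\cE$ the class of plurisubharmonic germs at $0\in\Cn$ on which $(dd^c)^n$ is defined in the sense of Cegrell and B\l ocki \cite{Ce,Bl}. It contains all germs that are locally bounded outside $0$. Our aim is to compute the residual mass
$$
\tau(u)=(dd^cu)^n(\{0\}),\qquad u\in\cE .
$$

For $b\in(0,\infty)^n$, let
$$
\nu(u,b)=-\lim_{R\to+\infty}R^{-1}\max\{u(z):\ |z_k|=e^{-Rb_k},\ 1\le k\le n\}
$$
be the directional Lelong number \cite{Ki}. With $\Rnp$ the closed orthant, the {\it Newton polyhedron} of $u$ is
$$
\Gamma_u=\{x\in\Rnp:\ \la b,x\ra\ge\nu(u,b)\ \ \forall b\in(0,\infty)^n\}.
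$$
Using the local indicators of \cite{LR}, Rashkovskii \cite{R00} proved that for an isolated singularity
\begin{equation}
\tau(u)\ge N(u):=n!\,\Vol(\Theta_u),\qquad \Theta_u=\Rnp\setminus\Gamma_u .
\label{eq:newton}
\end{equation}
The value $N(u)$ is the {\it Newton number} of $u$, and (\ref{eq:newton}) extends Kouchnirenko's bound \cite{Ko} for the multiplicity of a holomorphic mapping. The same paper asks when equality holds and gives a sufficient condition.

A sharper lower bound is the limit of the masses of Demailly's analytic approximations of $u$. It is exact for tame and, more generally, asymptotically analytic singularities \cite{BFJ,R13}. For analytic singularities the mass is itself a covolume, that of a Newton--Okounkov body \cite{Mu,KK}. These methods cannot give $\tau(u)$ in general. C.~Li \cite{Li} showed that $\tau(u)$ is not determined by the multiplier ideals of the multiples of $u$. L.~Li and M.~Xia \cite{LX} then constructed, for every $n\ge2$, an isolated singularity with zero Lelong number and $\tau(u)=1$. For their function $\Theta_u$ is empty and all these multiplier ideals are trivial.

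We show that $\tau(u)$ is nevertheless always a covolume. Let $\cL$ be the class of plurisubharmonic functions $v\not\equiv-\infty$ on $\Cn$ with $v\le A\log^+|z|+C$ for some constants $A,C$. We write $v\preceq u$ if $v\le u+O(1)$ on some neighbourhood of $0$. The {\it Newton polytope} $Q_v$ of $v\in\cL$ (cf. \cite{R01}) is the compact convex subset of $\Rnp$ with support function
\begin{equation}
h_v(b)=\lim_{R\to+\infty}R^{-1}\max\{v(z):\ |z_k|=e^{Rb_k},\ 1\le k\le n\},\quad b\in\Rn .
\label{eq:hv}
\end{equation}

{\it Definition 1.} A {\it frame} is an ordered basis $\alpha=(a^1,\ldots,a^n)$ of $\Rn$. It is {\it positive} if $a^1\in(0,\infty)^n$. For a compact convex set $Q$, let $\ell_\alpha(Q)$ be the point obtained by maximizing $\la a^1,\cdot\ra$ on $Q$, then $\la a^2,\cdot\ra$ on the resulting face, and so on. The {\it leading exponent} of $v\in\cL$ is $\ell_\alpha(v)=\ell_\alpha(Q_v)$. For a germ $u$ we put
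$$
\Gamma_u^\alpha=\overline{\{\ell_\alpha(v):\ v\in\cL,\ v\preceq u\}},\qquad
\Theta_u^\alpha=\Rnp\setminus\Gamma_u^\alpha .
$$

If $v=\log|P|$ with $P$ a polynomial, then $\ell_\alpha(v)$ is the exponent of the leading monomial of $P$. Our main result (Theorem~\ref{th:main}) is that for every $u\in\cE$ and every positive frame, $\Gamma_u^\alpha$ is a convex subset of $\Gamma_u$ and
\begin{equation}
\tau(u)=n!\,\Vol(\Theta_u^\alpha).
\label{eq:main}
\end{equation}
So (\ref{eq:newton}) expresses the inclusion $\Theta_u\subset\Theta_u^\alpha$. We get the exact value of $\tau(u)-N(u)$ and a necessary and sufficient condition for it to vanish (Theorem~\ref{th:defect}). We also get a growth characteristic that bounds $\tau(u)$ from below and, unlike the Lelong number, vanishes exactly when $\tau(u)$ does (Theorem~\ref{th:dir}).

Formula (\ref{eq:main}) comes from a global identity (Theorem~\ref{th:global}): the non-pluripolar Monge--Amp\`ere mass of any $\varphi\in\cL$ is $n!$ times the volume of the set of leading exponents of its minorants. This sharpens the bound by $n!\,\Vol(Q_\varphi)$ from \cite{R01}. The idea of forming convex bodies from exponents of currents is taken from the theory of transcendental and partial Okounkov bodies \cite{DRWXZ,Xia}. The partial bodies of \cite{Xia} depend only on multiplier ideals, so their volume can exceed the non-pluripolar mass. The bodies used here distinguish potentials with the same multiplier ideals.

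We rely on the following known facts. For $v\in\cL$, let $\MA(v)$ be the non-pluripolar Monge--Amp\`ere measure of $v$ on $\Cn$ \cite{BT87}, and $\cM(v)<\infty$ its total mass. Let $P(v,w)$ be the largest plurisubharmonic minorant of $\min\{v,w\}$, or $-\infty$ if there is none. Finitely many functions of $\cL$ can be regarded as potentials in one K\"ahler class on $\mathbf{P}^n$, so the results on compact manifolds apply to them.

\medskip
{\bf Theorem A.} {\sl Let $v,w,h\in\cL$ and $p=P(v,w)$.
\begin{enumerate}
\item[(a)] {\rm\cite{WN}} If $v\le w+C$ on $\Cn$, then $\cM(v)\le\cM(w)$.
\item[(b)] {\rm\cite[Lemma 5.1, Th.~5.4]{DDL1}} If $\max\{v,w\}\le h$ and $\cM(v)+\cM(w)>\cM(h)$, then $p\in\cL$ and $\cM(p)\ge\cM(v)+\cM(w)-\cM(h)$.
\item[(c)] {\rm\cite[Th.~3.6]{DDL2}} If $p\in\cL$, then $\MA(p)\le\mathbf{1}_{\{p=v\}}\MA(v)+\mathbf{1}_{\{p=w\}}\MA(w)$.
\item[(d)] {\rm\cite[Lemma 2.9]{DDL2}} If $v\le w$, then $\mathbf{1}_{\{v=w\}}\MA(v)\le\mathbf{1}_{\{v=w\}}\MA(w)$.
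\end{enumerate}}

In the last section we ask whether entire functions can be replaced by germs, and leading exponents by initial ones. The covolume obtained in this way turns out to be
\begin{equation}
\htau(u)=\lim_{N\to\infty}\tau(\max\{u,N\log|z|\})
\label{eq:hat}
\end{equation}
(Theorem~\ref{th:germ}). This is the regularized mass studied by Pham Hoang Hiep \cite{P1,P2}. It equals $\tau(u)$ if $u$ has a finite \L ojasiewicz exponent, but not for the function of \cite{LX}. Thus the passage to infinity in Definition~1 cannot be dropped.

\section{Newton polytopes and leading exponents}

Throughout, $D$ is the unit polydisk, $\Tn$ is its distinguished boundary, and $\Log z=(\log|z_1|,\ldots,\log|z_n|)$. For $E\subset\Rn$ we abbreviate
$$
V(E)=n!\,\Vol(E).
$$
Compact convex sets are assumed nonempty. For such a set $Q\subset\Rnp$, let $h_Q$ be its support function and $H_Q\in\cL$ the plurisubharmonic extension of $h_Q(\Log z)$ to $\Cn$. The relation between the complex and real Monge--Amp\`ere operators (see \cite[Section 3]{R00}) gives
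\begin{equation}
\MA(H_Q)\ \text{is carried by}\ \Tn,\qquad \cM(H_Q)=V(Q).
\label{eq:toric}
\end{equation}

For $v\in\cL$, put $f_v(t)=\max\{v(z):\Log z=t\}$. This function is convex on $\Rn$ and increasing in each variable. It has at most linear growth, hence is Lipschitz. Its recession function is $h_v$ from (\ref{eq:hv}), so the set $Q_v\subset\Rnp$ is well defined and
\begin{equation}
f_v(t+s)-f_v(t)\le h_v(s),\qquad t,s\in\Rn .
\label{eq:rec}
\end{equation}
In particular, $Q_v$ contains all subgradients of $f_v$.

\begin{prop}
Let $v,w\in\cL$ and let $\alpha$ be a frame.
\begin{enumerate}
\item[(a)] A compact convex set $Q\subset\Rnp$ contains $Q_v$ if and only if $v\le H_Q+C$ for some $C$.
\item[(b)] $\ell_\alpha(\lambda v+\mu w)=\lambda\ell_\alpha(v)+\mu\ell_\alpha(w)$ for $\lambda,\mu>0$.
\item[(c)] $\Gamma_v=Q_v+\Rnp$. If $v\preceq u$, then $Q_v\subset\Gamma_u$.
\end{enumerate}
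\label{pr:poly}
\end{prop}

{\it Proof.} Statement (a) follows from (\ref{eq:hv}) and from (\ref{eq:rec}) with $t=0$.

Let $\bar f_v(t)\le f_v(t)$ be the mean value of $v$ on the torus $\{\Log z=t\}$, and let $c=(\log2,\ldots,\log2)$. The Poisson kernel of a polydisk is at least $3^{-n}$ on the polydisk of half the radius. Applying this to $v-f_v(t)\le0$, we get
$$
f_v(t)-\bar f_v(t)\le3^n\,[f_v(t)-f_v(t-c)]\le 3^nh_v(c).
$$
So $h_v$ is also the recession function of $\bar f_v$, which is linear in $v$. Hence $Q_{\lambda v+\mu w}=\lambda Q_v+\mu Q_w$. The face of a Minkowski sum in a given direction is the sum of the faces, and (b) follows.

For $b\in(0,\infty)^n$ we have $\nu(v,b)=-h_v(-b)=\min_{Q_v}\la b,\cdot\ra$, and $v\preceq u$ implies $\nu(v,b)\ge\nu(u,b)$. This proves (c).

\medskip
The next statement says that leading points can be cut off by thin slices, in one direction for several sets at once.

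\begin{prop}
Let $Q_0,\ldots,Q_r$ be compact convex sets, $\alpha$ a frame and $\varepsilon>0$. There exist $b\in\Rn\setminus\{0\}$ and $\eta>0$ such that for each $i$,
$$
y\in Q_i,\quad \la b,y\ra\ge h_{Q_i}(b)-\eta\quad\Longrightarrow\quad|y-\ell_\alpha(Q_i)|<\varepsilon .
$$
\label{pr:slice}
\end{prop}

{\it Proof.} Put $F_i^0=Q_i$, and let $F_i^j$ be the face of $F_i^{j-1}$ on which $\la a^j,\cdot\ra$ is maximal. Then $F_i^n=\{\ell_\alpha(Q_i)\}$. By descending induction we find vectors $b^j$ such that, for each $i$, all maximum points of $\la b^j,\cdot\ra$ on $F_i^{j-1}$ lie in the open $\varepsilon$-ball about $\ell_\alpha(Q_i)$.

Take $b^n=a^n$. Given $b^{j+1}$, let $y_\delta$ maximize $\la a^j+\delta b^{j+1},\cdot\ra$ on $F_i^{j-1}$, where $\delta>0$. Then $\la b^{j+1},y_\delta\ra\ge\la b^{j+1},y\ra$ for all $y\in F_i^j$. So every limit point of $y_\delta$ as $\delta\to0$ belongs to $F_i^j$ and maximizes $\la b^{j+1},\cdot\ra$ there. Hence $b^j=a^j+\delta b^{j+1}$ has the required property for small $\delta$. Take $b=b^1$. The number $\eta$ exists by compactness.

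\section{Masses of entire functions}

In this section $\alpha$ is an arbitrary frame. We first show that distinct leading exponents force the presence of mass.

\begin{prop}
Let $v_0,\ldots,v_r\in\cL$, $x_i=\ell_\alpha(v_i)$ and $Q=\conv\{x_0,\ldots,x_r\}$. Then
$\cM(\max_iv_i)\ge V(Q)$.
\label{pr:lower}
\end{prop}

{\it Proof.} Given $m\in\mathbf{N}$, apply Proposition~\ref{pr:slice} to the sets $Q_{v_i}$ with $\varepsilon=1/m$. Let $y$ be a subgradient of $f_{v_i}$ at $Rb+s$, where $|s|\le1$. Then $y\in Q_{v_i}$ and $\la y,Rb+s\ra\ge f_{v_i}(Rb+s)-f_{v_i}(0)$. Since $f_{v_i}$ is Lipschitz and $f_{v_i}(Rb)/R\to h_{v_i}(b)$, this gives $\la b,y\ra\ge h_{v_i}(b)-\eta$ for all sufficiently large $R$, uniformly in $s$ and $y$. Thus $|y-x_i|<1/m$. Setting $t^m=Rb$ for one such $R$, we obtain
\begin{equation}
|f_{v_i}(t^m+s)-f_{v_i}(t^m)-\la x_i,s\ra|\le1/m,\qquad |s|\le1,\quad 0\le i\le r .
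\label{eq:affine}
\end{equation}

Put $v_{i,m}(z)=v_i(e^{t^m_1}z_1,\ldots,e^{t^m_n}z_n)-f_{v_i}(t^m)$ and $G=\{z:|\Log z|<1\}$. By (\ref{eq:affine}), the plurisubharmonic functions
$$
w_{i,m}=v_{i,m}-\la x_i,\Log z\ra-1/m
$$
are nonpositive on $G$, and their maximum on $\Tn$ is $-1/m$. So they form a relatively compact sequence in $L^1_{loc}(G)$. By Hartogs' lemma each plurisubharmonic limit attains the value $0$ on $\Tn$, and hence vanishes identically. Thus $w_{i,m}\to0$ in $L^1_{loc}(G)$.

For $K\Subset G'\Subset G$ and $\delta>0$, the Chern--Levine--Nirenberg inequality (see \cite{De}) gives
$$
\mathrm{Cap}\,(K\cap\{w_{i,m}<-\delta\},G)\le C\delta^{-1}\|w_{i,m}\|_{L^1(G')}\longrightarrow0 .
$$
Therefore $\psi_m=\max_iv_{i,m}$ converges to $H_Q$ in capacity on compact subsets of $G$.

The functions $\psi'_m=\max\{\psi_m,H_Q-1\}$ are uniformly bounded on $G$, so $(dd^c\psi'_m)^n\to(dd^cH_Q)^n$ there by Xing's theorem \cite{Xing}. These measures are uniformly dominated by the capacity, so their masses on $K\cap\{\psi_m\le H_Q-1\}$ tend to zero. On $\{\psi_m>H_Q-1\}$ they coincide with $\MA(\psi_m)$, by locality in the plurifine topology \cite{BT87}. Together with (\ref{eq:toric}), this gives $\liminf\cM(\psi_m)\ge V(Q)$.

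Up to a linear change of variables, $\psi_m$ differs from $\max_iv_i$ by a bounded function. By Theorem~A(a), $\cM(\psi_m)=\cM(\max_iv_i)$ for every $m$, and the proof is complete.

\begin{theo}
For $\varphi\in\cL$ and any frame $\alpha$, the set
$$
\Delta^\alpha(\varphi)=\overline{\{\ell_\alpha(v):\ v\in\cL,\ v\le\varphi\ \text{on}\ \Cn\}}
$$
is a compact convex subset of $Q_\varphi$, and
$$
\cM(\varphi)=n!\,\Vol(\Delta^\alpha(\varphi)).
$$
\label{th:global}
\end{theo}

{\it Proof.} Write $\Delta=\Delta^\alpha(\varphi)$. The first assertion follows from Proposition~\ref{pr:poly}. Any compact subset of the interior of $\Delta$ lies in the convex hull of finitely many points $\ell_\alpha(v_i)$ with $v_i\le\varphi$. So Proposition~\ref{pr:lower} and Theorem~A(a) give $V(\Delta)\le\cM(\varphi)$.

For the opposite inequality, we cut slices off the Newton polytope and control the loss of mass. For a compact convex set $Q\subset Q_\varphi$, put
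$$
\varphi_Q=P(\varphi,H_Q),\qquad m(Q)=\cM(\varphi_Q),
$$
with $m(Q)=0$ if $\varphi_Q\equiv-\infty$. By Theorem~A(a), Proposition~\ref{pr:poly}(a) and (\ref{eq:toric}), we have $m(Q)\le V(Q)$ and
\begin{equation}
\cM(v)\le m(Q_v)\qquad\text{for all }v\in\cL,\ v\le\varphi .
\label{eq:mq}
\end{equation}
Moreover,
\begin{equation}
m(Q)\ge m(Q')-V(Q'\setminus Q)\qquad\text{if }Q\subset Q' .
\label{eq:lip}
\end{equation}
Indeed, this is trivial if the right-hand side is nonpositive. Otherwise it is Theorem~A(b) for $v=\varphi_{Q'}$, $w=H_Q$ and $h=H_{Q'}$, because $P(\varphi_{Q'},H_Q)=\varphi_Q$.

Suppose that $V(\Delta)<\cM(\varphi)$. Choose an open set $U\supset\Delta$ with $\delta=\cM(\varphi)-V(U)>0$. Let $\cQ$ be the family of compact convex sets $Q\subset Q_\varphi$ satisfying
$$
m(Q)\ge V(Q\cap U)+\delta .
$$
By (\ref{eq:mq}), $Q_\varphi\in\cQ$. Every $Q\in\cQ$ has $V(Q)\ge\delta$.

We claim that $\cQ$ has a minimal element. Start with $Q_1=Q_\varphi$. Choose $Q_{j+1}\in\cQ$ inside $Q_j$ whose volume is within $1/j$ of the infimum of the volumes of all members of $\cQ$ inside $Q_j$. Let $Q=\bigcap_jQ_j$. Since $V(Q_j\setminus Q)\to0$, (\ref{eq:lip}) shows that $Q\in\cQ$. Any member of $\cQ$ contained in $Q$ has the same positive volume as $Q$, and so equals $Q$ by convexity.

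As $m(Q)>0$, the function $\psi=\varphi_Q$ belongs to $\cL$, and $Q_\psi\subset Q$. By (\ref{eq:mq}), $m(Q_\psi)\ge\cM(\psi)=m(Q)$, so $Q_\psi\in\cQ$. Hence $Q_\psi=Q$ and
$$
\ell_\alpha(Q)=\ell_\alpha(\psi)\in\Delta\subset U .
$$
By Proposition~\ref{pr:slice}, there are $b\ne0$ and $\eta>0$ such that the set
$$
Q^-=\{y\in Q:\ \la b,y\ra\le h_Q(b)-\eta\}
$$
satisfies $Q\setminus Q^-\subset U$. Decreasing $\eta$, we may assume that $Q^-$ is nonempty. Then by (\ref{eq:lip}),
$$
m(Q^-)\ge V(Q\cap U)+\delta-V(Q\setminus Q^-)=V(Q^-\cap U)+\delta .
$$
So $Q^-\in\cQ$, contrary to the minimality of $Q$. This proves the theorem.

\section{Residual masses}

Let $\cF(D)$ be Cegrell's class. It consists of the limits of decreasing sequences of bounded plurisubharmonic functions on $D$ with zero boundary values and uniformly bounded total masses. A germ belongs to $\cE$ if and only if, after a dilation and the subtraction of a constant, it agrees near $0$ with a function from $\cF(D)$ \cite{Ce,Bl}. These operations change none of the masses and convex sets attached to a germ. So we may always assume that $u\in\cF(D)$.

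\medskip
{\bf Theorem B} (\cite{Ce,Ce2,Bl}, \cite[Lemma 4.1]{ACCP}). {\sl
\begin{enumerate}
\item[(a)] If $f\in\cF(D)$ and $g$ is plurisubharmonic with $f\le g\le0$, then $g\in\cF(D)$ and $\int_D(dd^cg)^n\le\int_D(dd^cf)^n<\infty$.
\item[(b)] The operator $(dd^c)^n$ is weakly continuous along monotone sequences in $\cF(D)$ with limit in $\cF(D)$. The measure $(dd^cf)^n$ vanishes on every open set where $f$ is maximal.
\item[(c)] The class $\cE$ is a convex cone. If $u\in\cE$ and $u\preceq w$, then $w\in\cE$ and $\tau(w)\le\tau(u)$.
\end{enumerate}}

We will use the Green function of a singularity, introduced in \cite{R06}. For $u\in\cF(D)$ and $k\ge2$, put
$$
g_k=\sup\{w\in PSH(D):\ w\le0,\ \ w\le u+k\ \text{on}\ \{|z|<1/k\}\}.
$$
These functions are plurisubharmonic and increase with $k$. Let $g$ be the upper semicontinuous regularization of their limit. The following properties are known; we include the short proof.

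\begin{prop}
The functions $g_k$ and $g$ belong to $\cF(D)$, $g_k\preceq u\le g$, and
$$
(dd^cg)^n=\tau(u)\,\delta_0,\qquad \int_D(dd^cg_k)^n\to\tau(u).
$$
Every nonpositive $v\in PSH(D)$ with $v\preceq u$ satisfies $v\le g$.
\label{pr:green}
\end{prop}

{\it Proof.} The relations $u\le g_k\le g\le0$ and $g_k\preceq u$, and the last assertion, are immediate from the definition. By Theorem~B, $g_k,g\in\cF(D)$ and $\tau(g_k)=\tau(u)\ge\tau(g)$. The function $g_k$ is maximal outside $\{|z|\le1/k\}$, so $(dd^cg_k)^n$ is carried by this ball. Passing to the limit, we get $(dd^cg)^n=c\,\delta_0$ with $c=\lim\int_D(dd^cg_k)^n\ge\tau(u)$. Also $c=\tau(g)\le\tau(u)$.

\medskip
Fix $a\in(0,\infty)^n$. For $B>0$, set
$$
\rho(z)=\max_k\frac{\log|z_k|}{a_k},\qquad S_B=\{x\in\Rnp:\ \la a,x\ra\le B\}.
$$
Then $H_{S_B}=B\max\{\rho,0\}$ and $V(S_B)=\tau(B\rho)=B^n/(a_1\cdots a_n)$. For $u\in\cE$, define
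$$
\cL_B(u)=\{v\in\cL:\ v\preceq u,\ Q_v\subset S_B\},\qquad m_B(u)=\sup\{\cM(v):v\in\cL_B(u)\},
$$
with $m_B(u)=0$ if $\cL_B(u)$ is empty. Let $\Delta_B^\alpha(u)\subset S_B$ be the closure of the set $\{\ell_\alpha(v):v\in\cL_B(u)\}$.

\begin{prop}
$V(\Delta_B^\alpha(u))=m_B(u)$ for every frame $\alpha$.
\label{pr:family}
\end{prop}

{\it Proof.} If $v\in\cL_B(u)$, then $\Delta^\alpha(v)\subset\Delta_B^\alpha(u)$. So $m_B(u)\le V(\Delta_B^\alpha(u))$ by Theorem~\ref{th:global}. The class $\cL_B(u)$ is convex and closed under finite maxima. Hence the opposite inequality follows from Proposition~\ref{pr:lower}, as at the beginning of the proof of Theorem~\ref{th:global}.

\medskip
We now identify $\tau(u)$ with the mass lost by an entire function that is forced to have the singularity of $u$. The first half of the argument is a version of the subextension theorem of \cite{CKZ} with control of the mass.

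\begin{prop}
For $u\in\cE$ we have $V(S_B)-m_B(u)\le\tau(u)$ for all $B$, and
$$
\lim_{B\to\infty}\,[V(S_B)-m_B(u)]=\tau(u).
$$
\label{pr:loss}
\end{prop}

{\it Proof.} For $f\in\cF(D)$ and $R>0$, put
$$
f^R=\max\{f,R\rho,-R\}\ \text{ on }D,\qquad f^R=R\rho\ \text{ on }\Cn\setminus D .
$$
Since $f\le0$ and $\rho=0$ on $\partial D$, this function is plurisubharmonic. It satisfies $H_{S_R}-R\le f^R\le H_{S_R}$, so $\cM(f^R)=V(S_R)$. On $D$ it decreases to $f$ as $R\to\infty$. Below, $H=H_{S_B}$.

\smallskip
{\it The upper bound.} Let $f=g_k$ and $\sigma=\int_D(dd^cf)^n$. By Proposition~\ref{pr:green}, it suffices to show that $m_B(u)\ge V(S_B)-\sigma$. We may assume that $V(S_B)>\sigma$.

For $R\ge B$, let $p_R=P(f^R,H)$. Then $H-R\le p_R\le H$, so $\cM(p_R)=V(S_B)$. Outside $D$ we have $f^R\ge H$. Hence, by Theorems~A(c) and~B(a),
$$
\MA(p_R)(\{p_R<H\})\le\int_D(dd^cf^R)^n\le\sigma .
$$
By Theorem~A(d) and (\ref{eq:toric}), the rest of $\MA(p_R)$ is carried by $\Tn$. Thus
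\begin{equation}
\MA(p_R)(\Tn\cap\{p_R=H\})\ge V(S_B)-\sigma .
\label{eq:contact}
\end{equation}

As $R\to\infty$, the functions $\min\{f^R,H\}$ decrease. So $p_R$ decreases to a function $p\le H$, possibly $-\infty$, with $p\le f$ on $D$. Put $q_R=\max\{p_R,H-1\}$ and $q=\max\{p,H-1\}$. Let $\chi$ be a continuous function with compact support, $0\le\chi\le1$, and $\chi=1$ on $\Tn$. The Bedford--Taylor convergence theorem \cite{BT82}, plurifine locality and (\ref{eq:contact}) give
$$
\int\chi\,(q-H+1)(dd^cq)^n=\lim_{R\to\infty}\int\chi\,(q_R-H+1)(dd^cq_R)^n\ge V(S_B)-\sigma>0 .
$$
The factor $q-H+1$ lies in $[0,1]$ and vanishes on $\{p\le H-1\}$. Therefore $p\not\equiv-\infty$ and $\cM(p)\ge V(S_B)-\sigma$. Since $p\in\cL_B(u)$, the upper bound follows.

\smallskip
{\it The limit.} We may assume that $\tau(u)>0$. Then $g<0$ on $D$, and so $g^B<H$ on $D$. Let $v\in\cL_B(u)$. For $C>0$, put $v_C=P(v+C,H)$. This function differs from $v$ by a bounded term, so $\cM(v_C)=\cM(v)$. By Proposition~\ref{pr:green}, $v_C\le g$ on $D$. Hence $v_C\le g^B\le H$ on $\Cn$.

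It follows that the set $\{v_C=H\}$ is contained in $\{v_C=g^B\}\setminus D$. We apply Theorem~A(d) on this set and Theorem~A(c) on its complement, and get
$$
\cM(v)\le\MA(g^B)(\Cn\setminus D)+\MA(v)(\{v<H-C\}).
$$
The last term tends to $0$ as $C\to\infty$, because $\MA(v)$ is finite and does not charge $\{v=-\infty\}$. Thus
$$
V(S_B)-m_B(u)\ge\int_D(dd^cg^B)^n .
$$
(This is also true if $\cL_B(u)$ is empty.) As $B\to\infty$, the measures $(dd^cg^B)^n$ converge weakly on $D$ to $\tau(u)\delta_0$. So the lower limit of the right-hand side is at least $\tau(u)$, which completes the proof.

\begin{theo}
Let $u\in\cE$ and let $\alpha$ be a positive frame. Then $\Gamma_u^\alpha$ is a closed convex set with $\Gamma_u^\alpha+\Rnp=\Gamma_u^\alpha\subset\Gamma_u$, and
$$
\tau(u)=n!\,\Vol(\Theta_u^\alpha).
$$
\label{th:main}
\end{theo}

{\it Proof.} Convexity and the inclusion in $\Gamma_u$ follow from Proposition~\ref{pr:poly}. For $y\in\Rnp$, adding $\la y,\Log z\ra$ to $v$ preserves the relation $v\preceq u$ and shifts $\ell_\alpha(v)$ by $y$. So $\Gamma_u^\alpha+\Rnp=\Gamma_u^\alpha$.

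Take $a=a^1$ in the definition of $S_B$. The point $\ell_\alpha(v)$ maximizes $\la a,\cdot\ra$ on $Q_v$, so
\begin{equation}
Q_v\subset S_B\iff\ell_\alpha(v)\in S_B .
\label{eq:deg}
\end{equation}
Hence $\Delta_B^\alpha(u)$ and $\Gamma_u^\alpha\cap S_B$ can differ only on the hyperplane $\la a,x\ra=B$. By Proposition~\ref{pr:family},
$$
V(\Theta_u^\alpha\cap S_B)=V(S_B)-m_B(u).
$$
It remains to let $B\to\infty$ and apply Proposition~\ref{pr:loss}.

\medskip
This answers the question about equality in (\ref{eq:newton}). For isolated singularities, a criterion of a different kind, in terms of Green functions, follows from \cite{R06}.

\begin{theo}
For $u\in\cE$ and any positive frame $\alpha$,
$$
\tau(u)-N(u)=n!\,\Vol(\Gamma_u\setminus\Gamma_u^\alpha).
$$
Moreover, $\tau(u)=N(u)$ if and only if every extreme point of $\Gamma_u$ is a limit of leading exponents $\ell_\alpha(v)$ with $v\in\cL$, $v\preceq u$. In particular, this condition does not depend on $\alpha$.
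\label{th:defect}
\end{theo}

{\it Proof.} The formula is immediate from Theorem~\ref{th:main}. The sets $\Gamma_u^\alpha\subset\Gamma_u$ are closed and convex with nonempty interior, so their difference has volume zero only if they coincide. Finally, $\Gamma_u$ is the sum of $\Rnp$ and the convex hull of its extreme points.

\medskip
Next we strengthen the bound $\tau(u)\ge\nu(u,a)^n/(a_1\cdots a_n)$ from \cite{R00}. Put
$$
\omega(u,a)=\inf\{B>0:\ \exists\,v\in\cL,\ v\preceq u,\ v\le B\max\{\rho,0\}\ \text{on}\ \Cn\}.
$$

\begin{theo}
For $u\in\cE$ and $a\in(0,\infty)^n$, we have $\omega(u,a)\ge\nu(u,a)$ and
$$
\tau(u)\ge\frac{\omega(u,a)^n}{a_1\cdots a_n}.
$$
The mass $\tau(u)$ vanishes if and only if $\omega(u,a)=0$.
\label{th:dir}
\end{theo}

{\it Proof.} Choose a frame with $a^1=a$. By (\ref{eq:deg}), $\omega=\omega(u,a)$ is the minimum of $\la a,\cdot\ra$ on $\Gamma_u^\alpha\subset\Gamma_u$. So $\omega\ge\nu(u,a)$, and $\Theta_u^\alpha$ contains the interior of $S_\omega$. If $\omega=0$, then $0\in\Gamma_u^\alpha$ and $\Theta_u^\alpha$ is empty. Now apply Theorem~\ref{th:main}.

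\medskip
{\it Remarks.} 1. For $a=(1,\ldots,1)$, the lower bound in Theorem~\ref{th:dir} can also be obtained by applying the subextension theorem of \cite{CKZ} to the functions $g_k$.

2. Theorem~\ref{th:main} also gives upper bounds. For any family $v_i\in\cL$ with $v_i\preceq u$, the mass $\tau(u)$ is at most $n!$ times the covolume of $\conv\{\ell_\alpha(v_i)\}+\Rnp$.

3. By polarization, the mixed residual mass of $u_1,\ldots,u_n\in\cE$ is
$$
dd^cu_1\wedge\ldots\wedge dd^cu_n(\{0\})=\sum_{\emptyset\ne J\subset\{1,\ldots,n\}}(-1)^{n-|J|}\,\Vol(\Theta^\alpha_{u_J}),\qquad u_J=\sum_{j\in J}u_j .
$$

{\it Remark on analytic singularities.} Let $u=\log|f|$, where $f$ is a holomorphic mapping with an isolated zero at $0$, and let $I$ be the ideal generated by its components. If the germ of a nonzero polynomial $P$ lies in $I^k$, then $k^{-1}\log|P|\preceq u$. The leading monomials of these polynomials span a monomial ideal with the same colength as $I^k$. By \cite{Mu}, their exponents, divided by $k$, are dense in a convex set of covolume $e(I)/n!=\tau(u)/n!$, where $e(I)$ is the multiplicity. So this set is $\Gamma_u^\alpha$, and Theorem~\ref{th:main} reduces to the known formula for the multiplicity.

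\medskip
In general, polynomials are not enough. The following function is of the type constructed in \cite{Li}.

\medskip
{\it Example.} Let $\mu$ be a probability measure without atoms, with compact support $K\subset\mathbf{C}\setminus\{0\}$, whose logarithmic potential is $-\infty$ on all of $K$. The natural measure on a sufficiently thin Cantor set will do. For $\gamma>1$, put
$$
\varphi(z)=\int\log|z_2-\zeta z_1|\,d\mu(\zeta),\qquad u=\max\{\varphi,\gamma\log|z_1|\}.
$$
Near each point of $\mathbf{C}^2\setminus\{0\}$, the function $u$ is pluriharmonic or is the maximum of two pluriharmonic functions. So $(dd^cu)^2=\tau(u)\delta_0$. At infinity $u=\max\{\log|z_2|,\gamma\log|z_1|\}+O(1)$, whence $\tau(u)=\gamma$.

The polytope $Q_\varphi$ is the segment joining $(1,0)$ and $(0,1)$, and $N(u)=1$. If $a^1_2>a^1_1>0$, the functions $\varphi$ and $\gamma\log|z_1|$ have leading exponents $(0,1)$ and $(\gamma,0)$. Comparing volumes, we find
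$$
\Gamma_u^\alpha=\conv\{(0,1),(\gamma,0)\}+\mathbf{R}^2_+ .
$$
On the other hand, if $k^{-1}\log|P|\preceq u$, then $P$ vanishes at $0$ to order at least $\gamma k$ along infinitely many lines. Its order at $0$ is then at least $\gamma k$. So polynomials alone would give the value $\gamma^2$.

\section{Initial exponents of germs}

Let $\alpha$ be a positive frame, and take $a=a^1$ in the definitions of $\rho$ and $S_B$. For a plurisubharmonic germ $v$, the function $\la a,\cdot\ra$ attains its minimum $\nu(v,a)$ on a compact face of $\Gamma_v$. Minimizing $\la a^2,\cdot\ra,\ldots,\la a^n,\cdot\ra$ in turn, we arrive at a point $\iota_\alpha(v)$, the {\it initial exponent} of $v$. For $v\in\cL$, Proposition~\ref{pr:poly}(c) shows that $\iota_\alpha(v)=\ell_{-\alpha}(v)$, where $-\alpha=(-a^1,\ldots,-a^n)$. The local counterpart of $\Gamma_u^\alpha$ is
$$
\Lambda_u^\alpha=\overline{\{\iota_\alpha(v):\ v\ \text{is a plurisubharmonic germ},\ v\preceq u\}}\subset\Gamma_u .
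$$
It is convex, because directional Lelong numbers are additive.

Put $u_N=\max\{u,N\rho\}$. Since $\rho$ is comparable with $\log|z|$ near $0$, the mass (\ref{eq:hat}) is the increasing limit of $\tau(u_N)$. Like $\tau$, it is homogeneous of degree $n$ and increases when the germ becomes more singular.

We need a monotonicity property of $\tau-\htau$. For $n\ge2$ it also follows from the decomposition theorem \cite[Th.~C]{P1}. Here is a direct proof.

\begin{prop}
If $u,v\in\cE$ and $u+A\rho\preceq v\preceq u$ for some $A>0$, then
$$
\tau(v)-\htau(v)\ge\tau(u)-\htau(u).
$$
\label{pr:escape}
\end{prop}

{\it Proof.} After subtracting constants and increasing $A$, we have $u+A\rho\le v\le u<0$ on a small ball about $0$. Let $N>N'>A$, and put
$$
\lambda=\frac{N'}{N'-A},\qquad w=\max\{v,\lambda u\}.
$$
On the set $\{v<N'\rho\}$ we have $u<(N'-A)\rho$, so $v\ge u+A\rho\ge\lambda u$. Thus $w=v$ and $w_N=v_N$ there. On the set $\{v>N\rho\}$ we have $v_N=v$ and $w_N=w$.

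These two sets are plurifine open and cover the punctured ball. Therefore the identity
$$
(dd^cv)^n+(dd^cw_N)^n=(dd^cw)^n+(dd^cv_N)^n
$$
holds when each of the four functions is replaced by its maximum with $-j$. Letting $j\to\infty$, we obtain it as written. Taking the masses at $0$ and letting $N\to\infty$ gives $\tau(v)-\htau(v)=\tau(w)-\htau(w)$.

Since $\lambda u\le w\le u$, the right-hand side is at least $\tau(u)-\lambda^n\htau(u)$. Now let $N'\to\infty$.

\begin{theo}
For $u\in\cE$ and any positive frame $\alpha$,
$$
\htau(u)=n!\,\Vol(\Rnp\setminus\Lambda_u^\alpha).
$$
In particular, if $u\ge N\log|z|+O(1)$ near $0$ for some $N$, then $\tau(u)=n!\,\Vol(\Rnp\setminus\Lambda_u^\alpha)$.
\label{th:germ}
\end{theo}

{\it Proof.} We first bound the volume from above. Assume $u\in\cF(D)$, let $g$ be as in Proposition~\ref{pr:green}, and fix $A>0$. Let $w$ be the largest plurisubharmonic minorant of $\min\{g,A\rho\}$ on $D$. Then $g+A\rho\le w\le g$, so $w\in\cE$. We have $\htau(w)\ge\htau(A\rho)=V(S_A)$, $\tau(g)=\tau(u)$ and $\htau(g)\le\htau(u)$. Hence Proposition~\ref{pr:escape} gives
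\begin{equation}
\tau(w)\ge V(S_A)+\tau(u)-\htau(u).
\label{eq:tw}
\end{equation}

Let $v\in\cL_B(u)$ with $\iota_\alpha(v)\notin S_A$. Then $\la a,x\ra\ge A$ on $Q_v$, so $H_{Q_v}\le A\rho$ on $D$. Thus $v-C\le\min\{g,A\rho\}$ on $D$ for some $C$, and $v\in\cL_B(w)$. This shows that
$$
\Delta_B^{-\alpha}(u)\setminus S_A\subset\Delta_B^{-\alpha}(w).
$$
Since $\Delta_B^{-\alpha}(u)\subset\Lambda_u^\alpha$, Proposition~\ref{pr:family} yields
$$
V(\Lambda_u^\alpha\cap S_A)\ge m_B(u)-m_B(w).
$$
By Proposition~\ref{pr:loss}, the right-hand side tends to $\tau(w)-\tau(u)$ as $B\to\infty$. By (\ref{eq:tw}), we get $V(S_A\setminus\Lambda_u^\alpha)\le\htau(u)$ for every $A$.

For the lower bound, fix $0<N<A<B$. Let $v\preceq u$ be a germ with $\nu(v,a)<A$, and put $v'=\max\{v,A\rho\}\preceq u_N$. The polyhedron $\Gamma_{v'}$ is the closed convex hull of $\Gamma_v$ and $\{x\in\Rnp:\la a,x\ra\ge A\}$. Its face minimizing $\la a,\cdot\ra$ is therefore that of $\Gamma_v$, and $\iota_\alpha(v')=\iota_\alpha(v)$.

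Choose $r>0$ and $C$ such that $v'$ is defined and satisfies $v'\le C$ on $\{\rho<-r\}$. Define a function equal to $\max\{v'-C,B(\rho+r)\}$ on this set and to $B(\rho+r)$ outside it. This function is plurisubharmonic. Since $v'\ge A\rho$ and $B>A$, it equals $v'-C$ near $0$. So it belongs to $\cL_B(u_N)$ and has initial exponent $\iota_\alpha(v)$. We conclude that
$$
\Lambda_u^\alpha\cap\{\la a,x\ra<A\}\subset\Delta_B^{-\alpha}(u_N).
$$
The set $\Delta_B^{-\alpha}(u_N)$ also contains every $x\in S_B\setminus S_A$, because $\la x,\Log z\ra\le A\rho\le u_N$ near $0$ for such $x$. Hence
$$
V(S_A\setminus\Lambda_u^\alpha)\ge V(S_B\setminus\Delta_B^{-\alpha}(u_N))=V(S_B)-m_B(u_N).
$$
Letting $B\to\infty$, we obtain $V(\Rnp\setminus\Lambda_u^\alpha)\ge\tau(u_N)$ from Proposition~\ref{pr:loss}. As $N$ is arbitrary, the formula follows. Under the last hypothesis of the theorem, $\htau(u)=\tau(u)$ by Theorem~B(c).

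\medskip
{\it Remark.} We have thus expressed each term of the chain
$$
N(u)\le\htau(u)\le\tau(u)
$$
as $n!$ times a covolume, namely that of $\Gamma_u$, $\Lambda_u^\alpha$ and $\Gamma_u^\alpha$ respectively. The first inequality is strict in the Example of Section~4. The second is strict for the function of \cite{LX}. There $\iota_\alpha(u)=0$, so $\Lambda_u^\alpha=\Gamma_u=\Rnp$, whereas $\Theta_u^\alpha$ has volume $1/n!$.

\begin{thebibliography}{99}
\small

\bibitem{ACCP} P.~\AA hag, U.~Cegrell, R.~Czy\.z and Pham Hoang Hiep, {\it Monge--Amp\`ere measures on pluripolar sets}, J. Math. Pures Appl. 92 (2009), 613--627.

\bibitem{BT82} E.~Bedford and B.~A.~Taylor, {\it A new capacity for plurisubharmonic functions}, Acta Math. 149 (1982), 1--40.

\bibitem{BT87} E.~Bedford and B.~A.~Taylor, {\it Fine topology, \v Silov boundary, and $(dd^c)^n$}, J. Funct. Anal. 72 (1987), 225--251.

\bibitem{Bl} Z.~B\l ocki, {\it The domain of definition of the complex Monge--Amp\`ere operator}, Amer. J. Math. 128 (2006), 519--530.

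\bibitem{BFJ} S.~Boucksom, C.~Favre and M.~Jonsson, {\it Valuations and plurisubharmonic singularities}, Publ. Res. Inst. Math. Sci. 44 (2008), 449--494.

\bibitem{Ce} U.~Cegrell, {\it The general definition of the complex Monge--Amp\`ere operator}, Ann. Inst. Fourier 54 (2004), 159--179.

\bibitem{Ce2} U.~Cegrell, {\it Convergence in capacity}, Canad. Math. Bull. 55 (2012), 242--248.

\bibitem{CKZ} U.~Cegrell, S.~Ko\l odziej and A.~Zeriahi, {\it Subextension of plurisubharmonic functions with weak singularities}, Math. Z. 250 (2005), 7--22.

\bibitem{DDL1} T.~Darvas, E.~Di Nezza and C.~H.~Lu, {\it The metric geometry of singularity types}, J. Reine Angew. Math. 771 (2021), 137--170.

\bibitem{DDL2} T.~Darvas, E.~Di Nezza and C.~H.~Lu, {\it Relative pluripotential theory on compact K\"ahler manifolds}, arXiv:2303.11584.

\bibitem{DRWXZ} T.~Darvas, R.~Reboulet, D.~Witt Nystr\"om, M.~Xia and K.~Zhang, {\it Transcendental Okounkov bodies}, arXiv:2309.07584.

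\bibitem{De} J.-P.~Demailly, {\it Monge--Amp\`ere operators, Lelong numbers and intersection theory}, in: Complex Analysis and Geometry, Plenum, New York, 1993, 115--193.

\bibitem{KK} K.~Kaveh and A.~Khovanskii, {\it Convex bodies and multiplicities of ideals}, Proc. Steklov Inst. Math. 286 (2014), 268--284.

\bibitem{Ki} C.~O.~Kiselman, {\it Attenuating the singularities of plurisubharmonic functions}, Ann. Polon. Math. 60 (1994), 173--197.

\bibitem{Ko} A.~G.~Kouchnirenko, {\it Poly\`edres de Newton et nombres de Milnor}, Invent. Math. 32 (1976), 1--31.

\bibitem{LR} P.~Lelong and A.~Rashkovskii, {\it Local indicators for plurisubharmonic functions}, J. Math. Pures Appl. 78 (1999), 233--247.

\bibitem{Li} C.~Li, {\it Analytical approximations and Monge--Amp\`ere masses of plurisubharmonic singularities}, arXiv:2012.15599.

\bibitem{LX} L.~Li and M.~Xia, {\it A counterexample to the zero-mass conjecture}, arXiv:2607.26549.

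\bibitem{Mu} M.~Musta\c t\u a, {\it On multiplicities of graded sequences of ideals}, J. Algebra 256 (2002), 229--249.

\bibitem{P1} Pham Hoang Hiep, {\it Monge--Amp\`ere invariants and the classification of plurisubharmonic singularities}, arXiv:2612.27092.

\bibitem{P2} Pham Hoang Hiep, {\it Mixed Monge--Amp\`ere masses of real order and log canonical thresholds}, arXiv:2612.29182.

\bibitem{R00} A.~Rashkovskii, {\it Newton numbers and residual measures of plurisubharmonic functions}, Ann. Polon. Math. 75 (2000), 213--231; arXiv:math/9905062.

\bibitem{R01} A.~Rashkovskii, {\it Indicators for plurisubharmonic functions of logarithmic growth}, Indiana Univ. Math. J. 50 (2001), 1433--1446.

\bibitem{R06} A.~Rashkovskii, {\it Relative types and extremal problems for plurisubharmonic functions}, Int. Math. Res. Not. 2006, Art. ID 76283.

\bibitem{R13} A.~Rashkovskii, {\it Analytic approximations of plurisubharmonic singularities}, Math. Z. 275 (2013), 1217--1238.

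\bibitem{WN} D.~Witt Nystr\"om, {\it Monotonicity of non-pluripolar Monge--Amp\`ere masses}, Indiana Univ. Math. J. 68 (2019), 579--591.

\bibitem{Xia} M.~Xia, {\it Partial Okounkov bodies and Duistermaat--Heckman measures of non-Archimedean metrics}, arXiv:2112.04290.

\bibitem{Xing} Y.~Xing, {\it Continuity of the complex Monge--Amp\`ere operator}, Proc. Amer. Math. Soc. 124 (1996), 457--467.

\end{thebibliography}

\end{document}
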